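\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Ex{\mathbb{E}}
\def\M{\mathcal{M}}
\def\Lip{\mathrm{Lip}}
\def\Lipo{\mathrm{Lip}_0}
\def\diam{\operatorname{diam}}
\newcommand{\n}[1]{\left\|#1\right\|}

\begin{document}
\title[Prescribed $L_p$-distortions]{Prescribed $L_p$-distortions and ideals of Lipschitz maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a universal constant factor, all functions of the form $p\mapsto c_p(X)$, where $c_p(X)$ is the distortion of a metric space $X$ in $L_p$. They are the lower semicontinuous functions that are nondecreasing on $[1,2]$ and largest at $2$. Each of them is realized by a compact doubling space, and the $L_p$-factorization norms of Lipschitz maps produce no others. In particular, the set of exponents $p$ for which a metric space embeds into $L_p$ can be any $F_\sigma$ set compatible with the linear embeddings between $L_p$ spaces. This answers a question of Naor and Young. We also show that any countably many infinite-dimensional Banach spaces have a common compact doubling subset which embeds into a superreflexive space only if one of them is crudely finitely representable there. As a consequence, all Lipschitz maps between two Banach spaces factor through subsets of Hilbert spaces only when one of the two is isomorphic to a Hilbert space.
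\end{abstract}
\maketitle

\section*{Introduction}

A large part of the local theory of Banach spaces concerns the operators that factor through a subspace of an $L_p$ space, and the relations between these classes for different values of $p$. A theorem of S. Kwapie\'n \cite{Kw} shows that every operator from $L_r$ to $L_p$ factors through a Hilbert space when $p\le 2\le r<\infty$. The work of M. I. Kadec and A. Pe{\l}czy\'nski \cite{KP} implies that a Banach space which embeds into $L_p$ and $L_r$, with $p$ and $r$ finite, embeds into every $L_q$ in between. The Lipschitz counterpart of these classes is the ideal $\Gamma_p^{\Lip}$ of maps that factor through a subset of an $L_p$ space. Lipschitz factorizations were studied by W. B. Johnson, B. Maurey and G. Schechtman \cite{JMS} and by J. A. Ch\'avez-Dom\'inguez \cite{CD}, and in \cite{CCJV} this ideal was represented as the dual of a Lipschitz tensor product. Duality describes one ideal at a time, and it leaves open how the members of the scale are related.

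The basic case is that of the identity of a metric space $X$, whose factorization norm is the distortion $c_p(X)$ of $X$ in $L_p$. For each $2<r\le4$, A. Naor and R. Young \cite[Theorem 1.9]{NY} constructed a doubling space for which the set
$$
\mathcal P(X)=\{p\in[1,\infty)\colon c_p(X)<\infty\}
$$
equals $\{1\}\cup[r,\infty)$. They asked how complicated $\mathcal P(X)$ can be \cite[Question 1.11]{NY}. They also left open whether embeddings into $L_p$ and $L_r$ with $1<p<2<r<\infty$ force an embedding into a Hilbert space.

In this paper we give a complete answer, which describes the whole function $p\mapsto c_p(X)$. It is easy to see that this function is lower semicontinuous, nondecreasing on $[1,2]$ and largest at $2$. Our main result (Theorem \ref{thm-main}) says that there is no other restriction. For every $\psi\colon[1,\infty)\to[1,\infty]$ with these three properties there is a compact doubling space $X$ such that
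$$
C^{-1}\psi(p)\le c_p(X)\le C\psi(p)\qquad(1\le p<\infty),
$$
where $C$ is a universal constant. It follows that the sets $\mathcal P(X)$ are precisely $[1,\infty)$ and the unions of an initial segment of $[1,2)$ with an $F_\sigma$ subset of $(2,\infty)$. Thus $\mathcal P(X)$ can be a Cantor set in $[3,4]$, or the set of rational numbers greater than $2$, but not the set of irrational numbers greater than $2$.

The proof rests on the fact that, for superreflexive targets, the problem of preserving only \emph{some} of the distances of a metric space is equivalent to an ordinary embedding problem. To show this we stack parallel sheets over long labelled tubes, and fix their relative positions by means of a lexicographic extremum of partial derivatives. That device comes from the recent solution of the Lang--Plaut problem in \cite{OAI}, where the sheets lie over crossing strips in the plane and the target is finite-dimensional. Two ingredients are added here. The first is a three-dimensional arrangement in which only prescribed pairs of sheets ever come close, so that the other distances cannot be seen. The second is a way of expressing, by such partial conditions, that \emph{at least one} of several spaces embeds.

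The paper is organized as follows. Section \ref{s1} fixes the notation and lists the known results that we use. In Section \ref{s2} we introduce marked metric spaces and build a compact doubling space out of any sequence of them. Section \ref{s3} proves that the two have the same distortion, up to a constant, in every infinite-dimensional superreflexive space.

In Section \ref{s4} we pass to a linear version of marked spaces, for which alternatives are easy to express. Section \ref{s5} applies it to common subsets of arbitrary Banach spaces. There we show that, for $1<p<\infty$, the equality $\Lipo(E,F)=\Gamma_p^{\Lip}(E,F)$ holds only when $E$ or $F$ is isomorphic to a subspace of an $L_p$ space. Finally, Section \ref{s6} contains the characterization of the functions $p\mapsto c_p(X)$ and of the sets $\mathcal P(X)$.

\section{Notation and preliminary results}\label{s1}

All vector spaces are real, and $S_V$ is the unit sphere of a normed space $V$. We write $a\lesssim b$ when $a\le Cb$ for a universal constant $C$. An embedding of a metric space is always a bi-Lipschitz embedding. For a metric space $X$ and a Banach space $E$, the \emph{distortion} $c_E(X)\in[1,\infty]$ is the infimum of those $K\ge1$ for which some $f\colon X\to E$ satisfies
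\begin{equation}\label{eq-dist}
d(x,y)\le\n{f(x)-f(y)}\le Kd(x,y)
\end{equation}
for all $x,y\in X$.

For a Lipschitz map $f\colon X\to Y$ and $1\le p<\infty$, let $\gamma_p^{\Lip}(f)$ be the infimum of $\Lip(g)\Lip(h)$ over all factorizations $f=h\circ g$ through a subset of a space $L_p(\mu)$. For pointed spaces, $\Lipo(X,Y)$ is the set of Lipschitz maps that preserve the base point, and $\Gamma_p^{\Lip}(X,Y)$ consists of those with $\gamma_p^{\Lip}(f)<\infty$. We put $c_p(X)=\inf_\mu c_{L_p(\mu)}(X)$, which is $\gamma_p^{\Lip}(id_X)$ when $X$ has more than one point. For separable $X$ it is enough to use $L_p=L_p[0,1]$.

Define
$$
I_q=[q,2]\quad(1\le q\le2),\qquad I_q=\{2,q\}\quad(2<q<\infty).
$$
If $p\in I_q$, then every $L_p(\mu)$ is linearly isometric to a subspace of some $L_q(\nu)$. Ultraproducts of $L_p$ spaces are $L_p$ spaces. Every $n$-point subset of an $L_p$ space embeds isometrically into $\ell_p^N$ with $N=\binom n2$ \cite{Ball}.

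A Banach space $F$ is \emph{crudely finitely representable} in $E$ if its finite-dimensional subspaces are uniformly isomorphic to subspaces of $E$. A superreflexive space has an equivalent uniformly convex norm, and its ultrapowers are reflexive. Finite-dimensional subspaces of an ultrapower of $E$ are almost isometric to subspaces of $E$. A Lipschitz map from an open subset of $\R^n$ into a reflexive space is Fr\'echet differentiable almost everywhere, and on each segment it is the integral of its derivative along that segment. For these standard facts we refer to \cite{BL,He}.

A metric space is \emph{$\lambda$-doubling} if every bounded subset is a union of $\lambda$ sets of at most half its diameter. This property passes to subsets, the completion of a $\lambda$-doubling space is $\lambda^2$-doubling, and a bounded complete doubling space is compact. By a theorem of J. R. Lee and A. Naor \cite{LeeN}, a Lipschitz map from a doubling subset of a metric space into a Banach space has a Lipschitz extension to the whole space.

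\begin{lemma}\label{lem-glue}
Let $X_1,X_2,\dots$ be compact $\lambda$-doubling spaces. There is a compact $(\lambda+1)$-doubling space $X$ which contains a rescaled copy of each $X_k$ and satisfies $c_{\ell_p}(X)\le6\sup_kc_{\ell_p}(X_k)$ for $1\le p<\infty$.
\end{lemma}

\begin{proof}
Rescale so that $\diam X_k\le2^{-k}$, and let $X_\infty$ be a point. In the disjoint union $X$ of these spaces, put every point of $X_k$ at distance $2^{-k}$ from every point of $X_l$ when $k<l\le\infty$. This is a compact metric space. If a set of diameter $\rho$ meets more than one piece, it meets only pieces with $2^{-k}\le\rho$. All but at most one of these lie in a single set of diameter at most $\rho/2$, so $X$ is $(\lambda+1)$-doubling. Given $1$-Lipschitz embeddings $f_k\colon X_k\to\ell_p$, each vanishing at some point, send $x\in X_k$ to $(2^{-k},f_k(x))\in\R\oplus_p\ell_p$ and $X_\infty$ to $0$. Distances between different pieces are multiplied by factors between $1/2$ and $3$.
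\end{proof}

\section{Marked metric spaces}\label{s2}

This section is devoted to embedding problems in which only some of the distances matter, and to the construction of a metric space that encodes them.

\begin{definition}
A \emph{marked space} $(A,\M)$ is a finite metric space $A$ with at least two points, together with a set $\M$ of two-point subsets of $A$, called \emph{marked pairs}. For a Banach space $E$, we denote by $c_E(A,\M)$ the infimum of those $K\ge1$ for which some $f\colon A\to E$ satisfies \eqref{eq-dist} for all $\{x,y\}\in\M$.
\end{definition}

We first draw a marked space in $\R^3$. Identify $A$ with $\{1,\dots,N\}$, list the marked pairs as $\{a_k,b_k\}$ for $1\le k\le N'$, and put $m=1+\max\{N,N'\}$. The \emph{basic lines} and their labels are
\begin{align*}
\R\times\{a\}\times\{a\}&\quad\text{with label }a&&(1\le a\le N),\\
\{k\}\times\R\times\{a_k\}&\quad\text{with label }a_k&&(1\le k\le N'),\\
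\{k\}\times\{b_k\}\times\R&\quad\text{with label }b_k&&(1\le k\le N').
\end{align*}
A \emph{labelled line} is a translate of a basic line by a vector of $m\Z^3$, with the same label. Comparing coordinates modulo $m$, we see that a labelled line of the first kind meets only lines with its own label. Lines of the second and third kinds can meet only if they have the same index $k$. Therefore
\begin{equation}\label{eq-meet}
\text{the labels of two lines that meet are equal or form a marked pair.}
\end{equation}

Given $W=(W_1,W_2,W_3)\in\N^3$, let $\Delta$ be the diagonal matrix with entries $W_1,W_2,W_3$, and let $Q=(0,1)^3$. The \emph{tube} of a labelled line $L$ is the open set $\Delta(3L+Q)$. Two disjoint labelled lines differ by at least $1$ in a coordinate that is constant on both. Hence
\begin{equation}\label{eq-sep}
\n{y-y'}_\infty>2\quad\text{if $y$ and $y'$ lie in the tubes of two disjoint lines.}
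\end{equation}
Let $U(a)$ be the union of the tubes with label $a$, and put $U(0)=\R^3$. These sets are invariant under translations by $3m\Delta\Z^3$.

Now let $\mathcal A$ be a nonempty countable family of marked spaces. Rescaling does not change $c_E(A,\M)$, so we assume that $\diam A\le1/|A|$ for each of them. Choose a sequence $(A_j,\M_j,W^j)_{j\ge1}$ in which every element of $\mathcal A\times\N^3$ occurs infinitely often, and let $U_j(a)$ be the corresponding sets. Extend the metric $d_j$ of $A_j$ to $A_j\cup\{0\}$ by $d_j(0,a)=1$ for $a\in A_j$. Define
$$
\sigma_j=\frac1{|A_j|}\min_{a\ne b}d_j(a,b),\qquad r_1=1,\qquad r_{j+1}=\frac{\sigma_jr_j}8.
$$
A \emph{word} is a finitely supported sequence $w=(w_j)_{j\ge1}$ with $w_j\in A_j\cup\{0\}$. Its \emph{domain} is the open, possibly empty, set
$$
D_w=Q\cap\bigcap_{j\ge1}r_jU_j(w_j).
$$
Let $X_0=\{(x,w)\colon w\text{ is a word},\ x\in D_w\}$, with the metric
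$$
d\big((x,w),(x',w')\big)=\max\Big\{\n{x-x'}_\infty,\ \max_{j\ge1}r_jd_j(w_j,w_j')\Big\}.
$$
We denote the completion of $X_0$ by $X_{\mathcal A}$.

\begin{lemma}\label{lem-doubling}
The space $X_{\mathcal A}$ is compact and $2^{10}$-doubling.
\end{lemma}

\begin{proof}
Since $X_0$ is bounded, it suffices to show that it is $32$-doubling. Let $Y\subset X_0$ have diameter $\rho>0$. Its projection to $\R^3$ is covered by $8$ cubes of side $\rho/2$, and this is enough if $\rho/2\ge r_1$. Otherwise choose $j$ with $r_{j+1}\le\rho/2<r_j$. For $k<j$ the letter $w_k$ is constant on $Y$, because $\sigma_kr_k\ge8r_j>\rho$. The letters with $k>j$ contribute at most $\rho/2$ to any distance. By \eqref{eq-sep}, the projection of $Y$, dilated by $1/r_j$, meets at most one tube of level $j$ in each of the three directions. So $w_j$ takes at most $4$ values on $Y$. Sorting the points by their cube and by $w_j$ gives at most $32$ sets of diameter at most $\rho/2$.
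\end{proof}

The next lemma shows that the unmarked distances play no role when we embed $X_{\mathcal A}$. We write $c_E(\mathcal A)=\sup\{c_E(A,\M)\colon(A,\M)\in\mathcal A\}$.

\begin{lemma}\label{lem-upper}
For every infinite-dimensional Banach space $E$ we have $c_E(X_{\mathcal A})\lesssim c_E(\mathcal A)$.
\end{lemma}

\begin{proof}
Write $E=E_0\oplus E_1$, where $\dim E_1=4$ and the projection onto $E_1$ has norm at most $4$. Each finite-dimensional subspace of $E$ lies in $F\oplus E_1$ for some finite-dimensional $F\subset E_0$. Intersecting the kernels of finitely many functionals that $2$-norm $F$, we find a $4$-dimensional $G\subset E_0$ with $\n y\le2\n{y+z}$ for $y\in F$ and $z\in G$. Thus $F\oplus E_1$ is isomorphic to the subspace $F\oplus G$ of $E_0$ with a universal constant, and $c_{E_0}(\mathcal A)\lesssim c_E(\mathcal A)$. It is therefore enough to embed $X_0$ into $\ell_\infty^3\oplus_1\R\oplus_1E_0$ with distortion at most $6K$, for any finite $K>\max\{2,c_{E_0}(\mathcal A)\}$.

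Choose $\varphi_j\colon A_j\to E_0$ such that
$$
d_j(a,b)/K\le\n{\varphi_j(a)-\varphi_j(b)}\le d_j(a,b)\qquad(\{a,b\}\in\M_j).
$$
Translating separately on each component of the graph $(A_j,\M_j)$ and using $\diam A_j\le1/|A_j|$, we may assume that $\varphi_j$ takes values in the unit ball. Put $\chi_j(a)=1+\sigma_ja\in[1,2]$ for $a\in A_j$, and set $\chi_j(0)=0$ and $\varphi_j(0)=0$. Define
$$
\Phi(x,w)=\Big(x,\ \sum_jr_j\chi_j(w_j),\ \sum_jr_j\varphi_j(w_j)\Big).
$$

The distance between two points with the same word is preserved. Consider $(x,w)$ and $(x',w')$ whose words first differ at the index $j$, and let $a=w_j$ and $b=w_j'$. Their distance is $\max\{\n{x-x'}_\infty,\varrho\}$, where $\varrho=r_jd_j(a,b)$. Let $s$ and $t$ be the norms of the second and third components of $\Phi(x,w)-\Phi(x',w')$. Since $\sum_{k>j}2r_k\le\sigma_jr_j/2$, we have
$$
\big|s-r_j|\chi_j(a)-\chi_j(b)|\big|\le\frac{\sigma_jr_j}2,\qquad
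\big|t-r_j\n{\varphi_j(a)-\varphi_j(b)}\big|\le\frac{\sigma_jr_j}2.
$$
In particular $s+t\le5r_j$. There are three cases.
\begin{enumerate}[(i)]
\item If $\{a,b\}$ is marked, then $\sigma_j\le|\chi_j(a)-\chi_j(b)|\le d_j(a,b)$, and so $\varrho/K\le s+t\le3\varrho$.
\item If $a=0$ or $b=0$, then $\varrho=r_j$, and so $\varrho/2\le s+t\le5\varrho$.
\item Otherwise, \eqref{eq-meet} and \eqref{eq-sep} give $\n{x-x'}_\infty\ge r_j\ge\varrho$, and so $s+t\le5\n{x-x'}_\infty$.
\end{enumerate}
In each case $\Phi$ multiplies the distance by a factor between $1/K$ and $6$.
\end{proof}

\section{The realization theorem for marked metric spaces}\label{s3}

We turn to the converse of Lemma \ref{lem-upper}. Uniform convexity enters only through the following statement.

\begin{lemma}\label{lem-lex}
Let $(E,|\cdot|)$ be uniformly convex. Let $\mathcal K\subset[0,\infty)^3$ be nonempty and compact, and let $(\alpha_1,\alpha_2,\alpha_3)$ be its largest point in the lexicographic order. For every $\varepsilon>0$ there is $\eta(\varepsilon)>0$ with the following property. If $1\le i\le3$ and $Z_1,Z_2,Z_3$ are $E$-valued random vectors such that
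$$
(|Z_1|,|Z_2|,|Z_3|)\in\mathcal K\ \text{almost surely},\qquad|\Ex Z_k|\ge\alpha_k-\eta(\varepsilon)\quad(1\le k\le i),
$$
then $\Ex|Z_i-\Ex Z_i|\le\varepsilon$.
\end{lemma}

\begin{proof}
If not, there are $\varepsilon$, $i$ and a sequence of counterexamples $Z^n$ with $\eta=1/n$. After passing to a subsequence, the laws of $(|Z_1^n|,|Z_2^n|,|Z_3^n|)$ converge weakly to a probability measure $\mu$ on $\mathcal K$, and $\int t_k\,d\mu(t)\ge\alpha_k$ for $k\le i$. Since $t_1\le\alpha_1$ on $\mathcal K$, we get $t_1=\alpha_1$ almost everywhere. This forces $t_2\le\alpha_2$ almost everywhere, and continuing in the same way we obtain $t_k=\alpha_k$ almost everywhere for all $k\le i$. Hence $|Z_i^n|\to\alpha_i$ in mean, and consequently $|\Ex Z_i^n|\to\alpha_i$.

Let $e_n^*$ be a functional of norm one that norms $\Ex Z_i^n$. The variables $|Z_i^n|-e_n^*(Z_i^n)$ are nonnegative and their means tend to $0$. So $e_n^*(Z_i^n)\to\alpha_i$, and $|Z_i^n+\Ex Z_i^n|\to2\alpha_i$, in probability. By uniform convexity $|Z_i^n-\Ex Z_i^n|\to0$ in probability. These variables are uniformly bounded, so their means tend to $0$, a contradiction.
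\end{proof}

\begin{theorem}\label{thm-real}
Let $\mathcal A$ be a nonempty countable family of marked spaces. The compact $2^{10}$-doubling space $X_{\mathcal A}$ has the following properties:
\begin{enumerate}[(i)]
\item $c_E(X_{\mathcal A})\lesssim c_E(\mathcal A)$ for every infinite-dimensional Banach space $E$.
\item $c_E(X_{\mathcal A})\ge c_E(\mathcal A)$ for every superreflexive Banach space $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemmas \ref{lem-doubling} and \ref{lem-upper}, only (ii) remains. Let $f\colon X_0\to E$ satisfy \eqref{eq-dist}, and fix a uniformly convex norm on $E$ with $\n\cdot\le|\cdot|\le\beta\n\cdot$. For each word $w$, the map $f_w=f(\cdot,w)$ is Lipschitz on $D_w$. Let $\mathcal K$ be the closure of the set of triples
$$
\big(|\partial_1f_w(x)|,|\partial_2f_w(x)|,|\partial_3f_w(x)|\big),
$$
where $w$ is any word and $x\in D_w$ is any point of differentiability of $f_w$. This set is nonempty and compact. Let $\alpha_k$ and $\eta$ be given by Lemma \ref{lem-lex}.

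Fix $(A,\M)\in\mathcal A$, with its number $m$, and let $\varepsilon>0$. Put $B=\beta K+1$ and $W_3=1$. Choose positive integers $W_2$, $W_1$, $W_0$ in this order, each a multiple of the one before, so that
\begin{equation}\label{eq-W}
\frac{2B+1}{W_{i-1}}\le\min\Big\{\eta\Big(\frac\varepsilon{W_i}\Big),\frac\varepsilon{W_i}\Big\}\qquad(i=3,2,1).
\end{equation}
The matrix $\Delta$, the tubes and the sets $U(a)$ below are those of $(A,\M)$ and $W=(W_1,W_2,W_3)$. Next choose a word $w$ and a point $x_0\in D_w$ at which $f_w$ has a derivative $T$ with
\begin{equation}\label{eq-T}
|Te_k|\ge\alpha_k-1/W_0\qquad(k=1,2,3).
\end{equation}

\emph{Step 1: passing to a small scale.} Let $\Omega=(0,3mW_0)^3$. For each $j$, pick $z_j\in3mW_0\Z^3$ with $\n{r_jz_j-x_0}_\infty\le3mW_0r_j$. For all large $j$ we have $w_j=0$ and $r_j(z_j+\overline\Omega)\subset D_w$, and differentiability at $x_0$ gives
$$
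\big|f_w(r_j(z_j+y))-f_w(r_jz_j)-r_jTy\big|\le r_j\qquad(y\in\Omega).
$$
Fix such a $j$ with $(A_j,\M_j,W^j)=(A,\M,W)$. For $a\in A$, let $w^a$ be the word obtained from $w$ by changing its $j$-th letter to $a$. Since $U(a)$ is invariant under translation by $z_j$, we can define
$$
g_a(y)=\frac{f_{w^a}(r_j(z_j+y))-f_w(r_jz_j)}{r_j}-Ty\qquad(y\in U(a)\cap\Omega).
$$
The points $(x,w^a)$ and $(x,w)$ are at distance $r_j$, so $|g_a|\le B$. The points $(x,w^a)$ and $(x,w^b)$ are at distance $r_jd_j(a,b)$, so
\begin{equation}\label{eq-cross}
d_j(a,b)\le\n{g_a(y)-g_b(y)}\le Kd_j(a,b)\qquad(y\in U(a)\cap U(b)\cap\Omega).
\end{equation}

\emph{Step 2: the derivative along a tube is small.} Consider a tube with direction $e_i$ and label $a$ that meets $\Omega$. Its intersection with $\Omega$ is a box $\Pi$, with side $3mW_0$ in the direction $e_i$ and side $W_k$ in the direction $e_k$ for $k\ne i$. In particular, its sides in the directions $e_1,\dots,e_i$ are all at least $W_{i-1}$. Give $\Pi$ the normalized Lebesgue measure. Integrating along lines, we get
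$$
|\Ex\,\partial_kg_a|\le2B/W_{i-1}\qquad(1\le k\le i).
$$
The vectors $Z_k=Te_k+\partial_kg_a$, $k=1,2,3$, are the partial derivatives of $f_{w^a}$ at a common point. Hence the triple of their norms lies in $\mathcal K$ almost surely. By \eqref{eq-W} and \eqref{eq-T}, we have $|\Ex Z_k|\ge\alpha_k-\eta(\varepsilon/W_i)$ for $k\le i$. Lemma \ref{lem-lex} and \eqref{eq-W} now yield
\begin{equation}\label{eq-tube}
\Ex|\partial_ig_a|\le\Ex|Z_i-\Ex Z_i|+|\Ex\,\partial_ig_a|\le2\varepsilon/W_i.
\end{equation}

\emph{Step 3: choosing a copy of the basic lines.} Up to a null set, $\Omega$ is tiled by finitely many boxes $\omega+3m\Delta Q$ with $\omega\in3m\Delta\Z^3$. Choose one of them uniformly at random, choose $\xi\in Q$ uniformly and independently, and put
$$
\Psi(y)=\omega+\Delta(3y+\xi).
$$
Let $L$ be a basic line with direction $e_i$ and label $a$, and let $o_L$ be the oscillation of $g_a\circ\Psi$ on $L\cap[0,m-1]^3$. The line $\Psi(L)$ cuts the chosen box in a chord of length $3mW_i$, and $o_L$ is at most the integral of $|\partial_ig_a|$ over that chord. A uniform point of this random chord is uniformly distributed in the part of $\Omega$ covered by the tubes of the lines $L+mz$, $z\in\Z^3$. By \eqref{eq-tube}, the expectation of $o_L$ is at most $6m\varepsilon$. There are at most $3m$ basic lines, so we can fix $\omega$ and $\xi$ with $\sum_Lo_L\le18m^2\varepsilon$.

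Define $\varphi(a)=g_a(\Psi(0,a,a))$ for $a\in A$. Let $\{a,b\}$ be the $k$-th marked pair, with $a=a_k$ and $b=b_k$, and let $y=(k,b,a)$. The paths
$$
(0,a,a)\to(k,a,a)\to y\qquad\text{and}\qquad(0,b,b)\to(k,b,b)\to y
$$
run along basic lines with labels $a$ and $b$, respectively. Therefore $\varphi(a)-\varphi(b)$ is within $18m^2\varepsilon$ of $g_a(\Psi(y))-g_b(\Psi(y))$, and \eqref{eq-cross} gives
$$
d_j(a,b)-18m^2\varepsilon\le\n{\varphi(a)-\varphi(b)}\le Kd_j(a,b)+18m^2\varepsilon.
$$
The finite metric space $A$ and the number $m$ do not depend on $\varepsilon$. Letting $\varepsilon\to0$, we conclude that $c_E(A,\M)\le K$.
\end{proof}

\section{Systems of directions}\label{s4}

The marked spaces that we need come from linear problems, in which an operator is asked to preserve the length of some vectors only.

\begin{definition}
A \emph{system} is a subset $\Sigma$ of the unit sphere of a nonzero finite-dimensional normed space $V$ that spans $V$. For a Banach space $E$, we denote by $\kappa_E(\Sigma)$ the infimum of those $K$ for which some linear map $T\colon V\to E$ satisfies $1\le\n{Tv}\le K$ for all $v\in\Sigma$.
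\end{definition}

Two examples will be used. The number $\kappa_E(S_V)$ is the linear distortion of $V$ in $E$. If $A$ is a finite metric space with at least two points, the normalized molecules $(\delta_x-\delta_y)/d(x,y)$ form a system $\Sigma(A)$ in the Lipschitz-free space of $A$. Linear maps on that space correspond to maps on $A$ that vanish at a base point, so $\kappa_E(\Sigma(A))=c_E(A)$.

\begin{lemma}\label{lem-lin}
For every system $\Sigma\subset S_V$ there is a countable family $\mathcal A$ of marked subsets of $V$ such that $c_E(\mathcal A)\le\kappa_E(\Sigma)$ for every Banach space $E$, with equality when $E$ is superreflexive.
\end{lemma}

\begin{proof}
Take a countable dense set $\Sigma_0\subset\Sigma$ that contains a basis of $V$. The coordinates of the vectors of $\Sigma_0$ in this basis generate a countable field $\mathbb F\subset\R$. Let $V_0$ be the set of vectors with coordinates in $\mathbb F$. Mark a pair of points of $V_0$ when their difference is a multiple of a vector of $\Sigma_0$. Let $\mathcal A$ consist of an increasing sequence of finite sets $A_l\ni0$ with union $V_0$, with these marks. Restricting linear maps, we see that $c_E(\mathcal A)\le\kappa_E(\Sigma)$.

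Suppose that $E$ is superreflexive and $K>c_E(\mathcal A)$. Choose $\varphi_l\colon A_l\to E$ with $\varphi_l(0)=0$ that satisfies \eqref{eq-dist} on the marked pairs. By changing one coordinate at a time, any two points of $V_0$ can be joined by a path of marked pairs whose length is at most a fixed multiple of their distance. Hence the maps $\varphi_l$ induce a Lipschitz map $\varphi$ from $V_0$ into an ultrapower of $E$, which extends continuously to $V$. The inequalities
$$
|t|\le\n{\varphi(x+tv)-\varphi(x)}\le K|t|
$$
hold for $x\in V_0$, $t\in\mathbb F$ and $v\in\Sigma_0$, and by density for $x\in V$, $t\in\R$ and $v\in\Sigma$. The ultrapower is reflexive, so $\varphi$ has a derivative $T$ at some point, and $1\le\n{Tv}\le K$ on $\Sigma$. Since $T(V)$ is almost isometric to subspaces of $E$, we get $\kappa_E(\Sigma)\le K$.
\end{proof}

Applying Theorem \ref{thm-real} to the union of the families given by Lemma \ref{lem-lin}, we obtain the form of the realization theorem that will be used from now on.

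\begin{corollary}\label{cor-systems}
For every sequence of systems $(\Sigma_n)$ there is a compact $2^{10}$-doubling space $X$ such that $c_E(X)\lesssim\sup_n\kappa_E(\Sigma_n)$ when $E$ is infinite-dimensional, and $c_E(X)\ge\sup_n\kappa_E(\Sigma_n)$ when $E$ is superreflexive.
\end{corollary}

The advantage of systems is that they can express alternatives. The system constructed next says that either one of $\Sigma_1,\dots,\Sigma_N$ is well preserved, or the distortion is about $R$.

\begin{lemma}\label{lem-or}
Let $\Sigma_1,\dots,\Sigma_N$ be symmetric systems and let $2\le R<\infty$. There is a system $\Sigma=[\Sigma_1,\dots,\Sigma_N;R]$ such that, for every nonzero Banach space $E$,
$$
\Big(\frac1R+\sum_{i=1}^N\frac1{\kappa_E(\Sigma_i)}\Big)^{-1}\le\kappa_E(\Sigma)\le\min\big\{R,\,3\kappa_E(\Sigma_1),\dots,3\kappa_E(\Sigma_N)\big\}.
$$
\end{lemma}

\begin{proof}
Let $\Sigma_i\subset S_{V_i}$. In the $\ell_\infty$-sum $V=V_1\oplus\dots\oplus V_N\oplus\R$, put $e=(0,\dots,0,1)$ and
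$$
\Sigma=\big(\Sigma_1\times\dots\times\Sigma_N\times\{1/R\}\big)\cup\{e\}.
$$
These are unit vectors. By symmetry, each $v\in\Sigma_i$, regarded as a vector of $V$, is half the difference of two vectors of $\Sigma$. In particular $\Sigma$ spans $V$.

Fix $u\in S_E$. The map $(v_1,\dots,v_N,t)\mapsto Rtu$ shows that $\kappa_E(\Sigma)\le R$. If $T_i\colon V_i\to E$ satisfies $1\le\n{T_iv}\le K$ on $\Sigma_i$, then $(v_1,\dots,v_N,t)\mapsto T_iv_i+tu$ sends $\Sigma$ to vectors with norms between $1/2$ and $K+1/2$. Hence $\kappa_E(\Sigma)\le3K$.

Conversely, suppose that $1\le\n{Tv}\le K$ on $\Sigma$. Then $\n{Tv}\le K$ on each $\Sigma_i$, and therefore $\inf_{v\in\Sigma_i}\n{Tv}\le K/\kappa_E(\Sigma_i)$. For any choice of vectors $v_i\in\Sigma_i$ we have
$$
1\le\n{T(v_1,\dots,v_N,1/R)}\le\frac KR+\sum_{i=1}^N\n{Tv_i}.
$$
Taking the infimum over each $v_i$ separately gives the lower estimate.
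\end{proof}

\section{Common subsets of Banach spaces}\label{s5}

Our first application is not tied to the $L_p$ spaces. Let us say that a metric space $Y$ is \emph{locally embeddable} into $E$ if the numbers $c_E(A)$ are bounded as $A$ ranges over the finite subsets of $Y$. The next theorem says that the classes of superreflexive spaces defined in this way are stable under countable unions.

\begin{theorem}\label{thm-union}
Let $Y_1,Y_2,\dots$ be metric spaces with at least two points. There is a compact doubling space $X$ with the following properties:
\begin{enumerate}[(i)]
\item If $E$ is infinite-dimensional and some $Y_i$ is locally embeddable into $E$, then $X$ embeds into $E$.
\item If $E$ is superreflexive and $X$ embeds into $E$, then some $Y_i$ is locally embeddable into $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
The finite metric spaces fall into countably many classes, within each of which any two spaces are $2$-bi-Lipschitz equivalent. So there are finite sets $A_{i,1}\subset A_{i,2}\subset\dots\subset Y_i$, with at least two points, such that every finite subset of $Y_i$ embeds with distortion $2$ into one of them. Let $X$ be given by Corollary \ref{cor-systems} for the systems
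$$
\Sigma_{N,k}=[\Sigma(A_{1,k}),\dots,\Sigma(A_{N,k});N+1]\qquad(N,k\in\N).
$$
If $K=\sup_kc_E(A_{i,k})$ is finite for some $i$, then Lemma \ref{lem-or} bounds $\kappa_E(\Sigma_{N,k})$ by $3K$ when $N\ge i$, and by $i$ when $N<i$. This proves (i). If no $Y_i$ is locally embeddable into $E$, then $c_E(A_{i,k})\to\infty$ as $k\to\infty$ for every $i$. By Lemma \ref{lem-or}, $\sup_k\kappa_E(\Sigma_{N,k})\ge N+1$ for every $N$, and (ii) follows.
\end{proof}

\begin{corollary}\label{cor-common}
Let $F_1,F_2,\dots$ be infinite-dimensional Banach spaces. There is a compact doubling space that embeds into every $F_i$, and that embeds into a superreflexive space $E$ if and only if some $F_i$ is crudely finitely representable in $E$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm-union} with $Y_i=F_i$. Crude finite representability implies local embeddability. For superreflexive $E$ the converse follows from Lemma \ref{lem-lin}, applied to the spheres of the finite-dimensional subspaces of $F_i$.
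\end{proof}

\begin{remark}
The case $E=\ell_2$ rules out every bi-Lipschitz analogue of Kwapie\'n's characterization of Hilbert spaces by type $2$ and cotype $2$, in the following sense. Take countably many bi-Lipschitz invariant properties that pass to subsets, each enjoyed by some Banach space not isomorphic to a Hilbert space. Then some compact doubling space has all of them and does not embed into a Hilbert space.
\end{remark}

It was shown in \cite[Theorem 1.12]{NY} that, for $2<r<\infty$, some Lipschitz map from $\ell_r$ to $\ell_1$ does not belong to $\Gamma_2^{\Lip}$. We can now settle this question for every pair of Banach spaces.

\begin{corollary}\label{cor-coincide}
Let $1<p<\infty$ and let $E$ and $F$ be Banach spaces. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Lipo(E,F)=\Gamma_p^{\Lip}(E,F)$.
\item $E$ or $F$ is isomorphic to a subspace of some $L_p(\mu)$.
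\end{enumerate}
\end{corollary}

\begin{proof}
It is clear that (ii) implies (i). If (ii) fails, then both spaces are infinite-dimensional and, by an ultraproduct argument, neither is crudely finitely representable in $L_p$. Corollary \ref{cor-common} gives a doubling set $X\subset E$ with $c_p(X)=\infty$ and an embedding of $X$ into $F$. By the Lee--Naor theorem, a translate of this embedding extends to a map $f\in\Lipo(E,F)$. If $f=h\circ g$ were a Lipschitz factorization through a subset of $L_p(\mu)$, then $g|_X$ would be an embedding, which is impossible.
\end{proof}

By \cite{CCJV}, the duals of the Lipschitz tensor product $E\boxtimes F$ under the cross-norms $\pi$ and $w_{p'}$ are $\Lipo(E,F^*)$ and $\Gamma_p^{\Lip}(E,F^*)$, where $p'$ is the conjugate index of $p$. So for $1<p<\infty$ these two cross-norms are equivalent exactly when $E$ or $F^*$ is isomorphic to a subspace of an $L_p$ space.

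\section{The characterization theorem for $L_p$-distortions}\label{s6}

Two further points have to be addressed for the main theorem. There are uncountably many exponents, while the lower estimate in Lemma \ref{lem-or} deteriorates with the number of alternatives. In addition, $L_1$ is not superreflexive.

\subsection{Admissible functions}

\begin{definition}
A function $\psi\colon[1,\infty)\to[1,\infty]$ is \emph{admissible} if it is lower semicontinuous, nondecreasing on $[1,2]$, and satisfies $\psi(p)\le\psi(2)$ for all $p$.
\end{definition}

The last two conditions say together that $\psi(q)\le\psi(p)$ whenever $p\in I_q$.

\begin{proposition}\label{prop-nec}
If $f\colon X\to Y$ is a map between metric spaces with $\Lip(f)=1$, then $p\mapsto\gamma_p^{\Lip}(f)$ is admissible. In particular, $p\mapsto c_p(X)$ is admissible for every metric space $X$.
\end{proposition}

\begin{proof}
The isometric embeddings between $L_p$ spaces give $\gamma_q^{\Lip}(f)\le\gamma_p^{\Lip}(f)$ for $p\in I_q$. Note that $\gamma_p^{\Lip}(f)$ is the infimum of $\Lip(g)$ over the maps $g\colon X\to L_p(\mu)$ with $d(f(x),f(y))\le\n{g(x)-g(y)}$ for all $x,y$. Taking an ultraproduct over the finite sets $A\subset X$, we see that $\gamma_p^{\Lip}(f)=\sup_A\gamma_p^{\Lip}(f|_A)$. If $A$ has $n\ge2$ points, we may factor through $\ell_p^N$ with $N=\binom n2$, and so
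$$
\gamma_q^{\Lip}(f|_A)\le N^{|1/p-1/q|}\gamma_p^{\Lip}(f|_A)
$$
for all $p$ and $q$. Thus $p\mapsto\gamma_p^{\Lip}(f)$ is a supremum of continuous functions.
\end{proof}

\subsection{Two lemmas on distortion}

The first lemma is classical; its last case is the argument behind the $X_p$ inequality of \cite{JMST}. We include the proof because uniformity in $p$ is needed.

\begin{lemma}\label{lem-gap}
Let $1<q<\infty$ and $\delta>0$. If $p\in[1,\infty]$ satisfies $|1/p-1/s|\ge\delta$ for all $s\in I_q$, then $\kappa_{L_q}(S_{\ell_p^n})\ge n^{\delta/2}/C_q$ for all $n$, where $C_q$ depends only on $q$.
\end{lemma}

\begin{proof}
Let $T\colon\ell_p^n\to L_q$ satisfy $\mu\n x\le\n{Tx}\le\n x$, and put $f_i=Te_i$. If $p<s=\min\{q,2\}$, then $\mu n^{1/p}\le C_qn^{1/s}$ because $L_q$ has type $s$. If $p>s=\max\{q,2\}$, then $\mu n^{1/s}\le C_qn^{1/p}$ because $L_q$ has cotype $s$. In both cases $\mu\le C_qn^{-\delta}$.

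There remains the case $2<p<q$. Averaging over signs gives $\|(\sum f_i^2)^{1/2}\|_q\le n^{1/p}$. Let $\theta=n^{-1/2}$, and let $\zeta_1,\dots,\zeta_n$ be independent symmetric random variables with values in $\{-1,0,1\}$ and $\Ex|\zeta_i|=\theta$. By Jensen's inequality, and by Rosenthal's inequality \cite{Ro} applied at each point of $[0,1]$,
\begin{align*}
\mu(\theta n)^{1/p}\le\Big(\Ex\Big\|\sum_i\zeta_if_i\Big\|_q^q\Big)^{1/q}
&\le C_q\Big(\theta\sum_i\n{f_i}_q^q\Big)^{1/q}+C_q\theta^{1/2}\Big\|\Big(\sum_if_i^2\Big)^{1/2}\Big\|_q\\
&\le C_q\big((\theta n)^{1/q}+\theta^{1/2}n^{1/p}\big).
\end{align*}
Hence $\mu\le C_q\big((\theta n)^{1/q-1/p}+\theta^{1/2-1/p}\big)\le2C_qn^{-\delta/2}$.
\end{proof}

The second lemma is used only for the lower bound at $p=1$. Let $\mathbb H=\R^4\times\R$ be the five-dimensional Heisenberg group in exponential coordinates. We denote its dilations by $\delta_t(u,s)=(tu,t^2s)$ and its Carnot--Carath\'eodory metric by $d$. If $g^{-1}h=(u,s)$, then $d(g,h)$ is comparable to $|u|+|s|^{1/2}$, and $u=P(h)-P(g)$, where $P$ is the projection onto $\R^4$. Let $B_n$ be the word ball of radius $n$ in the integer lattice of $\mathbb H$; on this lattice the word metric is equivalent to $d$. Naor and Young \cite{NY18} proved that
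\begin{equation}\label{eq-NY}
c_1(B_n,d)\gtrsim\sqrt{\log n}.
\end{equation}
We combine this with an embedding of the kind found by V. Lafforgue and A. Naor \cite{LafN}, as is done in \cite{NY} for the three-dimensional group.

\begin{lemma}\label{lem-heis}
Let $R\ge1$ and $r>2$. There is a finite metric space $H$, doubling with a universal constant, such that $R\lesssim c_1(H)\le c_2(H)\lesssim R$ and $c_p(H)\lesssim1$ for all $p\ge r$.
\end{lemma}

\begin{proof}
Choose $n\ge3$ so large that $\theta=R/\sqrt{\log n}$ satisfies $\theta(\log n)^{1/r}\le1$. Let $H$ be $B_n$ with the metric
$$
d_\theta(g,h)=|P(g)-P(h)|+\theta d(g,h).
$$
On $\mathbb H$ this metric is left-invariant and homogeneous under dilations, so the measure of a ball of radius $t$ is proportional to $t^6$. Hence it is doubling with a universal constant. Since $\theta d\le d_\theta\lesssim d$, inequality \eqref{eq-NY} gives $c_1(H)\gtrsim R$.

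Let $\mathcal N$ be a maximal $1$-separated subset of $(\mathbb H,d)$. Let $\chi$ be a smooth function that equals $1$ on the closed unit ball and vanishes outside the open ball of radius $2$. Define $\phi\colon\mathbb H\to\ell_2(\mathcal N)$ by $\phi(g)=(\chi(z^{-1}g))_{z\in\mathcal N}$. At each point boundedly many coordinates are nonzero, and the left-invariant first derivatives of $\chi$ are bounded. So if $g^{-1}h=(u,s)$, then $\n{\phi(g)-\phi(h)}\lesssim\min\{1,|u|+|s|\}$. Moreover, $\n{\phi(g)-\phi(h)}\ge1$ when $d(g,h)\ge3$. The maps $\phi_j=2^j\phi\circ\delta_{2^{-j}}$ therefore satisfy
$$
\n{\phi_j(g)-\phi_j(h)}\lesssim|u|+\min\{2^j,2^{-j}d(g,h)^2\},
$$
and the left side is at least $2^j$ when $d(g,h)\ge3\cdot2^j$.

Let $J$ be the set of integers $j$ for which $[3\cdot2^j,6\cdot2^j)$ contains a distance of $(B_n,d)$. Then $|J|\lesssim\log n$. For $p\ge2$, the map $\Phi=(\phi_j)_{j\in J}$ from $B_n$ into $\ell_p^J(\ell_2)$ satisfies
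$$
d(g,h)\lesssim\n{\Phi(g)-\Phi(h)}\lesssim(\log n)^{1/p}|u|+d(g,h).
$$
An $\ell_p$-sum of Hilbert spaces embeds isometrically into an $L_p$ space, so the map $(P,\theta\Phi)$ shows that $c_p(H)\lesssim1+\theta(\log n)^{1/p}$. This gives both upper estimates.
\end{proof}

\subsection{The characterization theorem}

Together with Proposition \ref{prop-nec}, the next result describes all the functions $p\mapsto c_p(X)$, and all the functions $p\mapsto\gamma_p^{\Lip}(f)$, up to a universal factor.

\begin{theorem}\label{thm-main}
There is a universal constant $C$ such that, for every admissible function $\psi$, there is a compact $C$-doubling metric space $X$ with
$$
C^{-1}\psi(p)\le c_p(X)\le c_{\ell_p}(X)\le C\psi(p)\qquad(1\le p<\infty).
$$
\end{theorem}

\begin{proof}
For each integer $R\ge2$, let $P_R=\{p\colon\psi(p)\le R\}\cup\{\infty\}$. By lower semicontinuity, the reciprocals of the elements of $P_R$ form a compact subset of $[0,1]$. For $k\in\N$, divide $[0,1]$ into $k$ intervals of equal length, and choose one such reciprocal in each interval that contains one. This gives $p_1,\dots,p_N\in P_R$, with $1\le N\le k$, such that for every $p\in P_R$ the space $\ell_p^{2^k}$ is $2$-isomorphic to one of the spaces $V_i=\ell_{p_i}^{2^k}$. Put
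$$
\Sigma_{R,k}=[S_{V_1},\dots,S_{V_N};R],
$$
and let $X'$ be given by Corollary \ref{cor-systems} for all these systems.

Let $1\le p<\infty$. By Lemma \ref{lem-or}, $\kappa_{\ell_p}(\Sigma_{R,k})\le6$ if $p\in P_R$, and $\kappa_{\ell_p}(\Sigma_{R,k})\le R<\psi(p)$ otherwise. Hence $c_{\ell_p}(X')\lesssim\psi(p)$.

Now let $1<q<\infty$ and $2\le R<\psi(q)$. Since $\psi$ is admissible, $P_R$ is disjoint from $I_q$. By compactness there is $\delta>0$ with $|1/p-1/s|\ge\delta$ for all $p\in P_R$ and $s\in I_q$. As $L_q$ is superreflexive, Corollary \ref{cor-systems} and Lemmas \ref{lem-or} and \ref{lem-gap} give
$$
c_q(X')\ge\kappa_{L_q}(\Sigma_{R,k})\ge\Big(\frac1R+C_qk2^{-\delta k/2}\Big)^{-1}
$$
for every $k$. Letting $k\to\infty$, we get $c_q(X')\ge R$. This holds for every integer $R$ with $2\le R<\psi(q)$, and $c_q(X')\ge1$ in any case. Therefore $c_q(X')\ge\psi(q)/2$.

It remains to arrange the lower bound at $1$. For each integer $R$ with $2\le R<\psi(1)$ we have $\psi>R$ on $[1,2]$. By lower semicontinuity, $\psi>R$ on $[1,r]$ for some $r>2$. Let $H_R$ be given by Lemma \ref{lem-heis} for $R$ and $r$. Then $c_p(H_R)\le c_2(H_R)\lesssim R<\psi(p)$ for $p\le r$, and $c_p(H_R)\lesssim1$ for $p\ge r$. Since $H_R$ is finite, $c_{\ell_p}(H_R)=c_p(H_R)\lesssim\psi(p)$ for all $p$.

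Let $X$ be obtained by applying Lemma \ref{lem-glue} to $X'$ and the spaces $H_R$, with repetitions if there are only finitely many. The upper bounds are preserved up to a factor $6$, and the lower bounds for $q>1$ are inherited from $X'$. Finally, $c_1(X)\ge c_1(H_R)\gtrsim R$ for every integer $2\le R<\psi(1)$, so $c_1(X)\gtrsim\psi(1)$.
\end{proof}

\subsection{Sets of exponents}

We finish with the answer to \cite[Question 1.11]{NY} and its meaning for the ideals $\Gamma_p^{\Lip}$.

\begin{corollary}\label{cor-sets}
For a set $S\subset[1,\infty)$, the following are equivalent:
\begin{enumerate}[(i)]
\item $S=\mathcal P(X)$ for some compact doubling metric space $X$.
\item $S=\mathcal P(X)$ for some metric space $X$.
\item $S=\{p\colon\gamma_p^{\Lip}(f)<\infty\}$ for some Lipschitz map $f$.
\item Either $S=[1,\infty)$, or $S$ is the union of an initial segment of $[1,2)$ and an $F_\sigma$ subset of $(2,\infty)$, both possibly empty.
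\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii). Assume (iii). If $f$ is constant, then $S=[1,\infty)$. Otherwise, after rescaling, Proposition \ref{prop-nec} gives an admissible $\psi$ with $S=\bigcup_k\{p\colon\psi(p)\le k\}$. Each set in this union is closed, meets $[1,2]$ in an initial segment, and equals $[1,\infty)$ if it contains $2$. This proves (iv).

Assume (iv). If $S=[1,\infty)$, take $\psi=1$. Otherwise $S$ is the union of an increasing sequence of compact sets $S_k$, each of which meets $[1,2]$ in an initial segment of $[1,2)$. The function $\psi(p)=\inf\{k\in\N\colon p\in S_k\}$ is then admissible, and it is finite exactly on $S$. In both cases Theorem \ref{thm-main} gives (i).
\end{proof}

\begin{corollary}
Let $P\subset[1,\infty)$ and $1\le q<\infty$. Then $\bigcap_{p\in P}\Gamma_p^{\Lip}\subset\Gamma_q^{\Lip}$ if and only if $P\cap I_q\ne\emptyset$. If $P=\{p_1,\dots,p_n\}$, the same condition characterizes the inclusion $\Gamma_{p_1}^{\Lip}\circ\dots\circ\Gamma_{p_n}^{\Lip}\subset\Gamma_q^{\Lip}$.
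\end{corollary}

\begin{proof}
If $p\in P\cap I_q$, then $\Gamma_p^{\Lip}\subset\Gamma_q^{\Lip}$, and both inclusions follow. The set $S=[1,\infty)\setminus I_q$ satisfies condition (iv) of Corollary \ref{cor-sets}, so $S=\mathcal P(X)$ for some $X$. If $P\cap I_q=\emptyset$, the identity of $X$ belongs to the left side of each inclusion, but not to $\Gamma_q^{\Lip}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} K. Ball, \emph{Isometric embedding in $l_p$-spaces}, European J. Combin. \textbf{11} (1990), 305--311.

\bibitem{BL} Y. Benyamini and J. Lindenstrauss, \emph{Geometric nonlinear functional analysis. Vol. 1}, Amer. Math. Soc. Colloq. Publ., vol. 48, Providence, RI, 2000.

\bibitem{CCJV} M. G. Cabrera-Padilla, J. A. Ch\'avez-Dom\'inguez, A. Jim\'enez-Vargas and M. Villegas-Vallecillos, \emph{Duality for ideals of Lipschitz maps}, Banach J. Math. Anal. \textbf{11} (2017), 108--129.

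\bibitem{CD} J. A. Ch\'avez-Dom\'inguez, \emph{Lipschitz factorization through subsets of Hilbert space}, J. Math. Anal. Appl. \textbf{418} (2014), 344--356.

\bibitem{He} S. Heinrich, \emph{Ultraproducts in Banach space theory}, J. Reine Angew. Math. \textbf{313} (1980), 72--104.

\bibitem{JMS} W. B. Johnson, B. Maurey and G. Schechtman, \emph{Non-linear factorization of linear operators}, Bull. Lond. Math. Soc. \textbf{41} (2009), 663--668.

\bibitem{JMST} W. B. Johnson, B. Maurey, G. Schechtman and L. Tzafriri, \emph{Symmetric structures in Banach spaces}, Mem. Amer. Math. Soc. \textbf{19} (1979), no. 217.

\bibitem{KP} M. I. Kadec and A. Pe{\l}czy\'nski, \emph{Bases, lacunary sequences and complemented subspaces in the spaces $L_p$}, Studia Math. \textbf{21} (1962), 161--176.

\bibitem{Kw} S. Kwapie\'n, \emph{Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients}, Studia Math. \textbf{44} (1972), 583--595.

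\bibitem{LafN} V. Lafforgue and A. Naor, \emph{A doubling subset of $L_p$ for $p>2$ that is inherently infinite dimensional}, Geom. Dedicata \textbf{172} (2014), 387--398.

\bibitem{LeeN} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. \textbf{160} (2005), 59--95.

\bibitem{NY18} A. Naor and R. Young, \emph{Vertical perimeter versus horizontal perimeter}, Ann. of Math. (2) \textbf{188} (2018), 171--279.

\bibitem{NY} A. Naor and R. Young, \emph{Foliated corona decompositions}, Acta Math. \textbf{229} (2022), 55--200; numbering as in arXiv:2004.12522.

\bibitem{OAI} OpenAI, \emph{A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding}, preprint (2026), github.com/openai/math.

\bibitem{Ro} H. P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. \textbf{8} (1970), 273--303.

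\end{thebibliography}

\end{document}
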